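\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dep}{dp}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\dd}{|\mathbf{d}|}

\title{On the Integral Cohomology of Spaces of Rational Curves\\ on Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X\subset\PP^n$ be cut out by $s$ forms whose degrees sum to at most $n-1$, and suppose that $N=n-s$ is at least $3$. The genus-zero stable maps to $X$ form a closed substack of Kontsevich's space of stable maps to $\PP^n$. We prove a Lefschetz theorem for this inclusion, for curves of \emph{every} degree. Restriction is an isomorphism on integral cohomology below degree $N-2$. In degree $N-2$ it is injective, and the cylinder map identifies its cokernel with $H^N(X;\Z)/H^N(\PP^n;\Z)$. The range is optimal, and so is the bound on the degrees of the forms. Our result extends theorems of Clemens--Griffiths, Beauville--Donagi and Debarre--Manivel from lines to all rational curves, and determines the N\'eron--Severi groups of these moduli spaces when $N\ge5$.
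\end{abstract}

\section{Introduction}

Clemens and Griffiths \cite{CG} showed that the universal line identifies the third cohomology of a smooth cubic threefold with the first cohomology of its surface of lines. Beauville and Donagi \cite{BD} proved the analogous statement for cubic fourfolds, and Shimada \cite{Shi} and Voisin \cite[Thm.~1.13]{Voi} studied this \emph{cylinder map} for all Fano complete intersections. In lower degrees, a Lefschetz theorem holds. Debarre and Manivel \cite[Thm.~3.4]{DM} proved that the variety of lines on a general $N$-dimensional Fano complete intersection has the rational cohomology of the ambient Grassmannian in degrees below $N-2$. Diamond \cite{Dia} recently obtained the same conclusion over $\Z$, with no generality hypothesis.

Much less is known about rational curves of degree $e\ge2$. The ambient space $\overline{\M}_{0,m}(\PP^n,e)$ is well understood: its divisors were determined by Pandharipande \cite{Pan}, its Betti numbers by Getzler and Pandharipande \cite{GP}, and generators for its rational cohomology by Oprea \cite{Opr}. For a general hypersurface $X$ of degree at most $n-2$, Riedl and Yang \cite{RY}, building on Harris, Roth and Starr \cite{HRS}, proved that $\overline{\M}_{0,0}(X,e)$ is irreducible. This settles its $H^0$. To our knowledge, even its first two Betti numbers have remained unknown for general $e$. Browning and Sawin \cite{BS} do obtain stable cohomological information, but for non-compact spaces of parameterized curves on affine hypersurfaces whose dimension is exponential in their degree.

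In this work, we prove that the whole picture for lines persists in every degree $e$, as soon as the Fano index is at least two. We allow $X$ to be singular, reducible or nonreduced, and we allow its space of curves to have excess dimension.

The space of stable maps to $X$ is the zero locus of a section of a vector bundle. Sommese \cite{Som}, Tu \cite{Tu} and Diamond \cite{Dia} treat such loci by applying affine vanishing to the complement, and their arguments need the bundle to be ample or globally generated. Ours is neither: already for $e=2$, it has negative degree on a pencil of double covers of a line. We therefore stratify the complement by dual graphs and work with compact supports, as Arbarello and Cornalba \cite{AC} do for moduli of curves. On each stratum, we replace maps by tuples of polynomials, which form affine varieties, and then remove the tuples with common zeros, as Segal does \cite{Seg}.

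The difficulty is that each rational component costs three cohomological degrees, on account of its reparameterizations, while a curve can have arbitrarily many components. We recover exactly this amount by attaching the components one at a time, and bounding at each stage the perverse cohomology of \emph{all} the evaluation maps at once. The resulting estimate also shows that the first new classes are detected on configurations of concurrent lines, where we compute them directly.

\paragraph{Our result.}
We work over $\mathbb{C}$. We fix forms $\F=(F_1,\dots,F_s)$ on $V=\mathbb{C}^{n+1}$, of positive degrees $d_1,\dots,d_s$, with common zero scheme $X\subset\PP^n$. We write
\[
\dd=d_1+\dots+d_s,\qquad N=n-s,\qquad \iota=n+1-\dd .
\]
When $X$ is a smooth complete intersection, $N$ is its dimension and $\iota$ is its index. For $e\ge1$ and $m\ge0$, we write $\M=\overline{\M}_{0,m}(\PP^n,e)$ for the stack of stable maps \cite{FP}, and $\M(X)\subset\M$ for the closed substack of maps to $X$. Cohomology always means that of the stack; with rational coefficients, it agrees with that of the coarse space. Let $\pi$ be the universal curve and $\mathrm{ev}$ the universal map. The \emph{cylinder map} is $\gamma=\pi_*\mathrm{ev}^*:H^i(X)\to H^{i-2}(\M(X))$, where $\pi_*$ is integration along the fibers.

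\begin{theorem}\label{main}
Suppose that $\iota\ge2$ and $N\ge3$. For each $e\ge1$ and each $m\ge0$, the restriction map $H^i(\M;\Z)\to H^i(\M(X);\Z)$ is an isomorphism for $i<N-2$ and is injective for $i=N-2$. Moreover, the cylinder map induces an isomorphism
\[
H^N(X;\Z)\big/H^N(\PP^n;\Z)\ \xrightarrow{\ \sim\ }\ H^{N-2}(\M(X);\Z)\big/H^{N-2}(\M;\Z).
\]
\end{theorem}

In particular, $\M(X)$ is connected, and its Betti numbers below degree $N-2$ are those computed in \cite{GP}. For a smooth cubic threefold, we get $H^1(\M(X);\Z)\cong H^3(X;\Z)$ for every $e$. We deduce the Picard group in Corollary \ref{picard}, and show in Remarks \ref{sharp} and \ref{indexone} that neither hypothesis can be weakened.

\section{Arbarello and Cornalba's Approach}

In this section, we reduce Theorem \ref{main} to two statements about explicit varieties. We assume throughout that $\iota\ge2$ and $N\ge3$. Varieties may be reducible or empty. Unless we say otherwise, coefficients lie in an arbitrary field $\Lambda$.

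\begin{definition}
The \emph{depth} $\dep(K)$ of a bounded constructible complex $K$ on a variety $Y$ is the least $i$ for which the perverse cohomology sheaf ${}^pH^i(K)$ is nonzero; we set $\dep(0)=\infty$. For a morphism $f:Z\to Y$, we write $\dep(Z/Y)=\dep(Rf_!\Lambda)$. When $Y$ is a point, we write $\dep(Z)$; this is the least $i$ with $H^i_c(Z)\ne0$.
\end{definition}

We also use $\dep(Z)$ for separated Deligne--Mumford stacks. Here $H^i_c(Z)$ means the compactly supported cohomology of the coarse space, with coefficients in the derived direct image of $\Lambda$.

We recall the following facts from \cite[\S\S~1.4, 4.1, 4.2]{BBD}. Depth is local on $Y$. Pullback along a smooth morphism of relative dimension $r$ raises it by at least $r$. Pushforward along a closed immersion preserves it, and $R\kappa_*$ does not lower it if $\kappa$ is an open immersion. The depth of an external tensor product is at least the sum of the depths. Most importantly, we have Artin's theorem \cite[Cor.~4.1.2]{BBD}:
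\[
\dep(Rf_!K)\ge\dep(K)\quad\text{whenever $f$ is affine.}
\]
Finally, if $Z'\subset Z$ is open with complement $Z''$, then the localization triangle gives
\begin{equation}\label{triangle}
\dep(Z)\ge\min\{\dep(Z'),\dep(Z'')\},\qquad \dep(Z')\ge\min\{\dep(Z),\dep(Z'')+1\}.
\end{equation}
The same inequalities hold over any base, and with coefficients in any complex on $Z$.

\begin{lemma}\label{equations}
Let $K$ be a complex on $Y$, and let $W\subset Y$ be the common zero locus of $q$ sections of line bundles.
\begin{enumerate}
\item We have $\dep(K|_W)\ge\dep(K)-q$.
\item If $Y$ is affine, or if $Y$ is projective and the line bundles are ample, then $H^i_c(Y-W;K)=0$ for each $i<\dep(K)-q+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first claim, we may assume that $q=1$. The inclusion $\kappa$ of $Y-W$ is then affine, so that $\dep(\kappa_!\kappa^*K)\ge\dep(K)$, and the triangle $K\to K|_W\to\kappa_!\kappa^*K[1]$ gives the result. For the second, we divide $Y-W$ into the pieces on which the first $l-1$ sections vanish and the $l$th does not. Each piece is affine, and on it $K$ has depth at least $\dep(K)-q+1$. We conclude by Artin's theorem and \eqref{triangle}.
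\end{proof}

In particular, $\dep(X/X)\ge N$ and $\dep(\PP^n-X)\ge N+1$. We write
\[
\Pi=H^{N+1}_c(\PP^n-X)=H^{N+1}(\PP^n,X).
\]

\begin{lemma}\label{bundle}
Let $p:Z'\to Z$ be a fiber bundle with fiber $\Phi$, for which the sheaves $R^qp_!\Lambda$ are constant. For each morphism $Z\to Y$, we have $\dep(Z'/Y)=\dep(Z/Y)+\dep(\Phi)$. If $Y$ is a point, then $Z$ and $Z'$ may be stacks.
\end{lemma}
\begin{proof}
We write $a=\dep(\Phi)$ and $b=\dep(Z/Y)$. Truncation presents $Rp_!\Lambda$ as an extension, with subobject $H^a_c(\Phi)\otimes\Lambda[-a]$, of a complex built from constant sheaves in degrees greater than $a$. After we push forward to $Y$, the former has depth exactly $a+b$, and the latter has depth greater than $a+b$.
\end{proof}

The lemma applies to torsors under connected groups. Writing $\mathrm{Aff}$ for the group of automorphisms of $\A^1$, we have $\dep(\mathbb{G}_m)=1$, $\dep(\A^l)=2l$ and $\dep(\mathrm{Aff})=\dep(\mathrm{PGL}_2)=3$. We also need Galois covers $Z'\to Z$ with finite group $\Gamma$. For these, the Hochschild--Serre spectral sequence shows that $H_c^i(Z)=H_c^i(Z')^\Gamma$ for each $i\le\dep(Z')$.

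We now describe the strata of $\M$. By the \emph{type} $\tau$ of a stable map, we mean its dual graph, decorated with markings and degrees. We call the non-contracted components \emph{branches}. A \emph{joint} is a connected component of the union of the contracted components, the nodes and the marked points. Each joint maps to a single point of $\PP^n$, its \emph{position}. If the curve is irreducible and unmarked, then we choose an auxiliary point to serve as its only joint.

The joints and branches form a bipartite tree. We choose one joint as its \emph{root}. We number the branches $1,\dots,r$ in such a way that each branch $v$ meets a joint, its \emph{parent}, which either is the root or meets an earlier branch. We write $e_v$ for the degree of $v$ and $k_v$ for the number of its other joints, and we set
\[
\epsilon_v=e_v-1+k_v,\qquad \epsilon(\tau)=\epsilon_1+\dots+\epsilon_r .
\]
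Thus $\epsilon(\tau)=0$ exactly when each branch is a line and there is only one joint.

\begin{definition}\label{tower}
Let $W$ be either $X$ or $\PP^n$. We set $Z_0(W)=W$, viewed as the space of positions of the root. For $v\in\{1,\dots,r\}$, a point of $Z_v(W)$ consists of a point of $Z_{v-1}(W)$, a degree-$e_v$ map $f:\PP^1\to W$ which sends $\infty$ to the position of the parent of $v$, and a tuple of distinct points $p_1,\dots,p_{k_v}\in\A^1$. The other joints of $v$ have the positions $f(p_1),\dots,f(p_{k_v})$. We write $U_\tau=Z_r(\PP^n)-Z_r(X)$.
\end{definition}

Next, we let $P_e$ be the variety of tuples $(x,\ell_1,\dots,\ell_e)$, in which each $\ell_i\subset\PP^n$ is a line through the point $x$. We write $P_e(X)$ for the locus where $x$ and all the lines lie in $X$. The $i$th line defines a relative cylinder map $\gamma_i:\Pi\to H^{N-1}(P_e,P_e(X))$. We prove the following two statements in Section \ref{result}.
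\begin{itemize}
\item[(A)] For each type $\tau$, we have $\dep(U_\tau)\ge3r+N-1+\min\{1,\epsilon(\tau)\}$.
\item[(B)] The group $H^i(P_e,P_e(X))$ vanishes for $i<N-1$, and $(\gamma_1,\dots,\gamma_e):\Pi^{\oplus e}\to H^{N-1}(P_e,P_e(X))$ is an isomorphism.
\end{itemize}

\begin{lemma}\label{reduction}
If \textup{(A)} and \textup{(B)} hold over each field $\Lambda$, then Theorem \ref{main} holds.
\end{lemma}
\begin{proof}
We write $\mathcal{U}=\M-\M(X)$, so that $H^i(\M,\M(X))=H^i_c(\mathcal{U})$. This stack is stratified by the finitely many loci $\mathcal{U}_\tau$ of fixed type. Labeling the dual graph gives a finite Galois cover of $\mathcal{U}_\tau$, of the form $C_\tau\times[U_\tau/G]$. Here $C_\tau$ is the product of the moduli spaces of the contracted components. The group $G$ is $\mathrm{Aff}^r$, except in the irreducible unmarked case, where it is $\mathrm{PGL}_2$. In each case $\dep(G)=3r$. By (A) and Lemma \ref{bundle},
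\[
\dep(\mathcal{U}_\tau)\ge N-1+\min\{1,\epsilon(\tau)\}.
\]
By \eqref{triangle}, we conclude that $H^i_c(\mathcal{U})=0$ for $i<N-1$.

The types with $\epsilon(\tau)=0$ make up a closed substack $\mathcal{S}\subset\M$. Indeed, if $(m,e)\ne(0,1)$, then $\mathcal{S}$ is the image of the gluing map from $\overline{M}_{0,m+e}\times P_e$, where we read $\overline{M}_{0,2}$ as a point. This map is topologically a Galois cover of $\mathcal{S}$, with the symmetric group $S_e$ as its group. If $(m,e)=(0,1)$, then $P_1\to\mathcal{S}=\M$ is a $\PP^1$-bundle. Our bound shows that $H^{N-1}_c(\mathcal{U}-\mathcal{S})=0$. Using (B), and the connectedness of $\overline{M}_{0,m+e}$, we obtain in either case an injection
\[
H^{N-1}_c(\mathcal{U})\hookrightarrow H^{N-1}_c(\mathcal{U}\cap\mathcal{S})\cong H^{N-1}(P_e,P_e(X))^{S_e}\cong\Pi .
\]
Contracted components contribute nothing to the cylinder map, so $\gamma$ pulls back to $\gamma_1+\dots+\gamma_e$. The displayed injection is thus left inverse to $\gamma:\Pi\to H^{N-1}_c(\mathcal{U})$, and this map is an isomorphism.

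We pass to integer coefficients. All cohomology groups at issue are finitely generated, so $H^i(\M,\M(X);\Z)=0$ for $i<N-1$ by universal coefficients. Let $K$ be the cone of
\[
\gamma:R\Gamma(\PP^n,X;\Z)[2]\to R\Gamma(\M,\M(X);\Z).
\]
We have shown that $H^i(K\otimes^L\Lambda)=0$ for each $i<N-1$ and each field $\Lambda$. Hence $H^{N-2}(K)=0$, and $H^{N-1}(K)$ is torsion-free. It follows that $\gamma:H^{N+1}(\PP^n,X;\Z)\to H^{N-1}(\M,\M(X);\Z)$ is injective, with torsion-free cokernel. This cokernel vanishes, since it does so rationally.

Finally, $H^{N+1}(\PP^n;\Z)\to H^{N+1}(X;\Z)$ is injective, because $\dim X\ge N$. The boundary map $H^N(X;\Z)\to H^{N+1}(\PP^n,X;\Z)$ is therefore surjective. Since $\gamma$ is compatible with the long exact sequences of the two pairs, Theorem \ref{main} follows.
\end{proof}

\section{Main Result}\label{result}

Our first goal is to understand the effect of attaching a single branch. Until Lemma \ref{depth}, the letter $e$ denotes the degree of this branch. We fix varieties $Y$ and $Z$, together with morphisms $Z\to Y$ and $x:Z\to X$, and we write
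\[
a_1=\dep(Z/Y\times X),\qquad a_0=\dep(Z/Y).
\]
We let $\G$ be the derived direct image with compact supports of $\Lambda$ along $Z\to Y\times X$.

We write $\widehat X\subset V$ for the affine cone over $X$. We pull $\G$ back to $Y\times(\widehat X-0)$, and then apply $R\kappa_*$, where $\kappa$ is the inclusion into $Y\times\widehat X$. We call the result $\widehat\G$, and write $\G_0$ for its restriction to $Y\times\{0\}$.

\begin{lemma}\label{vertex}
We have $\dep(\widehat\G)\ge a_1+1$ and $\dep(\G_0)\ge a_0$.
\end{lemma}
\begin{proof}
The first claim follows from the behavior of depth under smooth pullback and under $R\kappa_*$. For the second, we factor $\kappa$ through $Y\times L$, where $L$ is the total space of $\mathcal{O}_X(-1)$. Since $L$ is locally trivial, the direct image on $Y\times L$ restricts along the zero section to an extension of $\G[-1]$ by $\G$. The map $L\to\widehat X$ is proper, and its fiber over $0$ is the zero section. By proper base change, $\G_0$ is an extension of $E[-1]$ by $E$, where $E$ is the direct image of $\G$ on $Y$. As $X$ is proper, $\dep(E)=a_0$.
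\end{proof}

We must keep track of points moving on the branch, and later of common zeros too. The following notion covers both. We fix a finite set $J$.

\begin{definition}
A \emph{parameter space} is a smooth affine variety $B$, of pure dimension $b$ say, with an action of $\mathbb{G}_a$ and with functions $p_j:B\to\A^1$, for $j\in J$, which are equivariant for translation. We require that $B$ either be a point or admit at least one equivariant function to $\A^1$. For $l\ge1$, we write $B[l]$ for the space of pairs $(\beta,h)$, where $\beta\in B$ and where $h(t)$ is a monic polynomial of degree $l$ with $h(p_j(\beta))\ne0$ for each $j\in J$.
\end{definition}

If $b>0$, then an equivariant function splits $B$ as the product of $\A^1$ with a smooth affine variety, so that $\dep(B)\ge b+1$. Letting $\mathbb{G}_a$ translate the roots of $h$, we see that $B[l]$ is a parameter space of dimension $b+l$; the mean of these roots is an equivariant function. The space $\mathrm{Conf}_k$ of $k$ distinct ordered points of $\A^1$ is a parameter space for each $J\subset\{1,\dots,k\}$.

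For $e\ge0$, we let $A_e$ be the space of polynomials $g=g_0t^e+g_1t^{e-1}+\dots+g_e$ with coefficients in $V$. We set
\[
Q(e,B)=\left\{(z,g,\beta)\in Z\times A_e\times B\ \middle|\ g_0\ne0,\ [g_0]=x(z),\ \F(g)=0,\ g(p_j(\beta))\ne0\text{ for each }j\in J\right\}.
\]
The points $[g(p_j(\beta))]$ define a map to $X^J$, so that $Q(e,B)$ lies over $Y\times X\times X^J$. We write $Q^\circ(e,B)$ for the open subset on which $g$ has no zero in $\A^1$.

We stratify $Q(e,B)$ by the degree $l$ of the greatest common divisor of the entries of $g$. The map $(z,g',\beta,h)\mapsto(z,hg',\beta)$ is a finite bijection, and hence a homeomorphism, from $Q^\circ(e-l,B[l])$ to the $l$th stratum. It commutes with the maps to $Y\times X\times X^J$. Over this base, or over any product of its factors, \eqref{triangle} therefore gives
\begin{equation}\label{segal}
\dep Q^\circ(e,B)\ge\min\Big\{\dep Q(e,B),\ \min_{1\le l\le e}\big(1+\dep Q^\circ(e-l,B[l])\big)\Big\}.
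\end{equation}

\begin{proposition}\label{inside}
Let $e\ge1$, $k\ge0$ and $J\subset\{1,\dots,k\}$. Let $Z^+$ be the variety of triples $(z,f,p)$, where $z\in Z$, $p\in\mathrm{Conf}_k$, and $f:\PP^1\to X$ is a degree-$e$ map with $f(\infty)=x(z)$. Map $Z^+$ to $X^J$ by the points $f(p_j)$. Then:
\begin{enumerate}
\item $\dep(Z^+/Y\times X\times X^J)\ge a_1+k+e+2$.
\item $\dep(Z^+/Y\times X^J)\ge\min\{a_1,a_0+c(e)\}+k+2$, where $c(e)=N$ if $J\ne\varnothing$ and $c(e)=e$ if $J=\varnothing$.
\end{enumerate}
\end{proposition}
\begin{proof}
The variety $Q^\circ(e,\mathrm{Conf}_k)$ is a $\mathbb{G}_m$-torsor over $Z^+$. By Lemma \ref{bundle}, it suffices to prove, for each $e\ge1$ and each parameter space $B$, that
\begin{align}
\dep(Q^\circ(e,B)/Y\times X\times X^J)&\ge a_1+b+e+3,\label{first}\\
\dep(Q^\circ(e,B)/Y\times X^J)&\ge\min\{a_1,a_0+c(e)\}+b+3.\label{second}
\end{align}
For $e\ge0$, we consider
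\[
T=\left\{(y,g,\beta)\in Y\times A_e\times B\ \middle|\ \F(g)=0,\ g(p_j(\beta))\ne0\text{ for each }j\in J\right\},
\]
and we write $K$ for the pullback of $\widehat\G$ to $T$ along $(y,g_0)$. Once $g_0\in\widehat X$, the condition $\F(g)=0$ amounts to $e\dd$ further equations. Thus $T$ is open in the zero locus of $e\dd$ functions on $Y\times\widehat X\times V^e\times B$. Lemmas \ref{vertex} and \ref{equations} give
\begin{equation}\label{depthK}
\dep(K)\ge a_1+1+(n+1)e+b-e\dd=a_1+1+\iota e+b .
\end{equation}
We write $T^*\subset T$ for the locus $g_0\ne0$. By base change, the direct images with compact supports of $K|_{T^*}$ agree with those of the constant sheaf on $Q(e,B)$. The maps $T\to Y\times X^J$ and $T^*\to Y\times X\times X^J$ are affine. Indeed, over a product of affine charts, each of the nonvanishing conditions becomes the nonvanishing of a single function.

\emph{Proof of \eqref{first}.} We suppose that $e+b>0$, and work over the chart of the middle factor $X$ on which a given linear form $\xi$ is nonzero. The group $\mathbb{G}_a$ acts on $T^*$, sending $(g(t),\beta)$ to $(g(t-\lambda),\lambda\cdot\beta)$, and it preserves both $g_0$ and the map to $Y\times X\times X^J$. There is an equivariant function to $\A^1$: we take $-\xi(g_1)/(e\,\xi(g_0))$ if $e\ge1$, and a function on $B$ if $e=0$. Over our chart, $T^*$ is therefore the product of $\A^1$ with the zero locus of this function, and $K$ is pulled back from that locus. Restricting to it lowers the bound \eqref{depthK} by $1$, and the factor $\A^1$ raises it by $2$. Artin's theorem gives
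\[
\dep(Q(e,B)/Y\times X\times X^J)\ge a_1+b+\iota e+2 .
\]
For $e\ge1$, we have $\iota e\ge e+1$, so that $Q(e,B)$ satisfies the bound in \eqref{first}. We now apply \eqref{segal} and induct on $e$. The terms with $l<e$ are at least $1+a_1+(b+l)+(e-l)+3$. Since $Q^\circ(0,B[e])=Q(0,B[e])$, the term with $l=e$ is at least $1+a_1+(b+e)+2$. This proves \eqref{first}.

\emph{Proof of \eqref{second}.} Let $e\ge1$. By \eqref{depthK} and Artin's theorem, the direct image of $K$ on $Y\times X^J$ has depth at least $a_1+b+3$. The complement $T-T^*$ equals $Y\times R$, where
\[
R=\left\{(g,\beta)\in A_{e-1}\times B\ \middle|\ \F(g)=0,\ g(p_j(\beta))\ne0\text{ for each }j\in J\right\},
\]
and $K$ restricts on it to $\G_0\boxtimes\Lambda$. We claim that
\begin{equation}\label{R}
\dep(R/X^J)\ge c(e)+b+2 .
\end{equation}
Indeed, $R$ is affine over $X^J$, and is open in the zero locus of $(e-1)\dd+s$ functions on a smooth variety of dimension $(n+1)e+b$. Hence $\dep(R/X^J)\ge N+1+\iota(e-1)+b$. This implies \eqref{R} unless $e=1$ and $J\ne\varnothing$. In that case, $b>0$ and $R=(\widehat X-0)\times B$, and the map to $X^J$ factors through the diagonal $X$. Lemma \ref{bundle} then gives $\dep(R/X^J)\ge(N+1)+(b+1)$, as required.

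By Lemma \ref{vertex} and \eqref{R}, the contribution of $T-T^*$ has depth at least $a_0+c(e)+b+2$. By \eqref{triangle}, $Q(e,B)$ satisfies the bound in \eqref{second}.

We again apply \eqref{segal} and induct on $e$. The terms with $l<e$ satisfy the bound, because $c(e-l)+l\ge c(e)$. For $l=e$, we note that $Q(0,B[e])$ is the product of $B[e]$ with a $\mathbb{G}_m$-torsor over $Z$. If $J=\varnothing$, then its depth over $Y$ is at least $a_0+1+(b+e+1)$. If $J\ne\varnothing$, then its map to $Y\times X^J$ factors through the diagonal $Y\times X$, and its depth is at least $a_1+1+(b+e+1)$. In either case, the term with $l=e$ satisfies the bound too.
\end{proof}

We need a companion estimate for a branch which leaves $X$.

\begin{proposition}\label{outside}
Let $Y$ be a point, and let $e\ge1$. Let $Z^-$ be the variety of pairs $(z,f)$, where $f:\PP^1\to\PP^n$ has degree $e$, satisfies $f(\infty)=x(z)$, and has image not contained in $X$. Then
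\[
\dep(Z^-)\ge\min\{a_1+3,\ a_0+N+e+1\}.
\]
\end{proposition}
\begin{proof}
We write $O(e)$ for the set of pairs $(z,g)\in Z\times A_e$ with $g_0\ne0$, $[g_0]=x(z)$ and $\F(g)\ne0$. We write $O^\circ(e)$ for the locus where $g$ has no zero. The latter is a $\mathbb{G}_m$-torsor over $Z^-$, so it suffices to show that its depth is at least
\[
\mu(e)=\min\{a_1+4,\ a_0+N+e+2\}.
\]
Let $T'=\{g\in A_e\mid g_0\in\widehat X,\ \F(g)\ne0\}$. This is the complement of the zero locus of $e\dd$ functions on the affine variety $\widehat X\times V^e$. By Lemmas \ref{vertex} and \ref{equations}, its compactly supported cohomology, with coefficients in the pullback of $\widehat\G$, vanishes below degree $a_1+2+\iota e\ge a_1+4$.

The locus $g_0=0$ in $T'$ is the complement of the zero locus of $(e-1)\dd+s$ functions on $A_{e-1}$, and the coefficients there are constant, with value $\G_0$. Its contribution vanishes below degree $a_0+N+2+\iota(e-1)$, which is at least $a_0+N+e+1$. The locus $g_0\ne0$ computes the cohomology of $O(e)$. By \eqref{triangle}, $\dep O(e)\ge\mu(e)$.

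The complement of $O^\circ(e)$ in $O(e)$ has the strata $O^\circ(e-l)\times\A^l$, for $1\le l<e$; there is no stratum with $l=e$, because $O(0)$ is empty. Since $1+\mu(e-l)+2l\ge\mu(e)$, the result follows by induction.
\end{proof}

We return to a type $\tau$, and to the varieties of Definition \ref{tower}. For each set $I$ of joints, each of which is the root or meets one of the first $v$ branches, their positions define a map $Z_v(X)\to X^I$. We bound all these maps together, because forgetting one joint requires information about a larger set of joints.

\begin{lemma}\label{depth}
For each $v\in\{0,\dots,r\}$ and each nonempty such set $I$, we have
\[
\dep(Z_v(X)/X^I)\ge3v+N+|I|-1,\qquad \dep(Z_v(X))\ge3v+\min\{1,\epsilon_1+\dots+\epsilon_v\}.
\]
\end{lemma}
\begin{proof}
For $v=0$, the claims say that $\dep(X/X)\ge N$ and $\dep(X)\ge0$. For $v\ge1$, we induct. We apply Proposition \ref{inside} with $Z=Z_{v-1}(X)$, $e=e_v$ and $k=k_v$, letting $x$ be the position of the parent $\omega$ of $v$. Then $Z^+=Z_v(X)$. We write $I=I_0\sqcup J$, where $J$ consists of the joints which first appear on the branch $v$. We note that $k_v\ge|J|$.

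If $\omega\in I_0$, then we take $Y=X^{I_0-\{\omega\}}$. By induction, $a_1\ge3(v-1)+N+|I_0|-1$. The first part of the proposition adds at least $|J|+3$, as required.

If $\omega\notin I_0$, then we take $Y=X^{I_0}$ and write $\alpha=3(v-1)+N+|I_0|$. By induction, $a_1\ge\alpha$. If $I_0\ne\varnothing$, then $a_0\ge\alpha-1$. If $I_0=\varnothing$, then $a_0\ge\alpha-N$ and $J\ne\varnothing$. In either case, $a_0+c(e_v)\ge\alpha$. The second part of the proposition gives the bound $\alpha+|J|+2=3v+N+|I|-1$.

Finally, we take $Y$ to be a point and $J=\varnothing$. Since $a_1\ge3(v-1)+N$, the second part of the proposition gives
\[
\dep(Z_v(X))\ge\min\{3v+N-1,\ \dep(Z_{v-1}(X))+3+\epsilon_v\}.
\]
This implies the remaining claim.
\end{proof}

\begin{proposition}\label{A}
Statement \textup{(A)} holds.
\end{proposition}
\begin{proof}
We first consider a branch $u$ on which we impose no condition. Attaching it amounts to pulling back a $\mathrm{PGL}_{n+1}$-homogeneous fiber bundle over $\PP^n$. Since $\PP^n$ is simply connected, Lemma \ref{bundle} applies. The fiber has depth at least $k_u+e_u+2=3+\epsilon_u$. This is the first part of Proposition \ref{inside}, with $X$ replaced by $\PP^n$, with $Y$ and $Z$ points, and with $J=\varnothing$.

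We now divide $U_\tau$ into locally closed pieces $U_0,\dots,U_r$. On $U_0$, the root lies outside $X$. For $v\ge1$, the piece $U_v$ is the locus on which the root and the first $v-1$ branches lie in $X$, while the branch $v$ does not.

The piece $U_0$ arises from $\PP^n-X$ by attaching $r$ unconstrained branches. Hence $\dep(U_0)\ge3r+N+1$.

For $v\ge1$, we form $Z^-$ from $Z=Z_{v-1}(X)$ as in Proposition \ref{outside}. The piece $U_v$ arises from $Z^-\times\mathrm{Conf}_{k_v}$ by attaching the remaining branches without constraint. By Lemma \ref{depth}, we have $a_1\ge3(v-1)+N$ and $a_0\ge3(v-1)+\min\{1,\sum_{u<v}\epsilon_u\}$. Since $\dep(\mathrm{Conf}_{k_v})\ge k_v$, we obtain
\[
\dep(U_v)\ge\min\Big\{3v+N,\ 3v+N-1+\min\Big\{1,\sum_{u<v}\epsilon_u\Big\}+\epsilon_v\Big\}+\sum_{u>v}(3+\epsilon_u).
\]
The right-hand side is at least $3r+N-1+\min\{1,\epsilon(\tau)\}$. We conclude by \eqref{triangle}.
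\end{proof}

In view of Lemma \ref{reduction}, the following proposition finishes the proof of Theorem \ref{main}.

\begin{proposition}\label{B}
Statement \textup{(B)} holds.
\end{proposition}
\begin{proof}
We fix $i\in\{1,\dots,e\}$ and write $Z=P_{i-1}(X)$, where $P_0(X)=X$. We claim that $Z$ is connected and that $\dep(Z/X)\ge N$. This is already known if $i=1$. If $i>1$, then we take a type $\tau$ with one joint and with $i-1$ branches, all of them lines. The variety $Z_{i-1}(\PP^n)$ is an $\mathrm{Aff}^{i-1}$-torsor over $P_{i-1}$. Lemmas \ref{depth} and \ref{bundle} give the bound on the depth. Likewise, Proposition \ref{A} shows that $H^j(P_{i-1},Z)=0$ for $j<N-1$. Since $N\ge3$, it follows that $Z$ is connected.

We let $O$ be the variety of pairs $(z,\ell)$, where $z\in Z$ and where $\ell$ is a line through $x(z)$ which is not contained in $X$. We let $E\to O$ be the $\A^1$-bundle with fibers $\ell-\{x(z)\}$. We can identify $E$ with the open subset of $Z\times\PP^n$ consisting of the pairs $(z,y)$ for which $\F(x(z)+ty)$ does not vanish identically in $t$. It contains $Z\times(\PP^n-X)$ as an open subset, with complement $E'\subset Z\times X$ say.

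We expand $F_j(x+ty)=\sum_{l=0}^{d_j}t^lF_{j,l}(x,y)$, where $F_{j,l}$ has bidegree $(d_j-l,l)$. On $X\times X$, the terms with $l=0$ and $l=d_j$ vanish. The other $\dd-s$ terms are sections of \emph{ample} line bundles, and $E'$ is the preimage of the complement of their common zero locus. Since $\dep(Z\times X/X\times X)\ge2N$, Lemma \ref{equations} gives
\[
\dep(E')\ge2N-(\dd-s)+1=N+\iota\ge N+2 .
\]
As $Z$ is compact and connected, we conclude that $\dep(E)\ge N+1$, and that the maps
\[
\Pi\longrightarrow H^{N+1}_c(Z\times(\PP^n-X))\longrightarrow H^{N+1}_c(E)\longrightarrow H^{N-1}_c(O)
\]
are all isomorphisms. They are pullback, extension by zero, and integration along the fibers. Their composite is the cylinder map of the family of lines over $O$, because $Z\times(\PP^n-X)$ is exactly the preimage of $\PP^n-X$ in that family. We also have $\dep(O)\ge N-1$.

For $0\le i\le e$, we now write $W_i\subset P_e$ for the locus on which $x$ and the first $i$ lines lie in $X$. The complement $P_e-W_0$ is a $(\PP^{n-1})^e$-bundle over $\PP^n-X$, so it has depth at least $N+1$. For $i\ge1$, the locus $W_{i-1}-W_i$ is a $(\PP^{n-1})^{e-i}$-bundle over $O$. It therefore has depth at least $N-1$, and $\gamma_i$ induces an isomorphism $\Pi\to H^{N-1}(W_{i-1},W_i)$. It follows that $H^j(P_e,W_i)=0$ for $j<N-1$, and that the sequence
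\[
0\to H^{N-1}(P_e,W_{i-1})\to H^{N-1}(P_e,W_i)\to H^{N-1}(W_{i-1},W_i)
\]
is exact. The map $\gamma_i$ is defined with values in the middle group, since the $i$th line lies in $X$ over $W_i$, and it splits the last arrow. By induction, $(\gamma_1,\dots,\gamma_i):\Pi^{\oplus i}\to H^{N-1}(P_e,W_i)$ is an isomorphism for each $i$. Since $W_e=P_e(X)$, the proof is complete.
\end{proof}

\begin{corollary}\label{picard}
If $\iota\ge2$ and $N\ge5$, then, for each $e\ge1$ and $m\ge0$,
\[
\Pic(\M(X))\cong\Pic(\M)\oplus H^1(\M(X),\mathcal{O}).
\]
In particular, the N\'eron--Severi group of $\M(X)$ is $\Pic(\M)$. If $\M(X)$ is normal, then the restriction map $\Pic(\M)\to\Pic(\M(X))$ is an isomorphism.
\end{corollary}
\begin{proof}
We use the exponential sequence, together with GAGA for proper stacks \cite{PY}. The coarse space of $\M$ is rational \cite{KP} and has quotient singularities, so that $H^i(\M,\mathcal{O})=0$ for $i>0$. Hence $H^1(\M;\Z)=0$ and $\Pic(\M)\cong H^2(\M;\Z)$. By Theorem \ref{main}, we have $H^1(\M(X);\Z)=0$, and the composite
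\[
\Pic(\M)\to\Pic(\M(X))\to H^2(\M(X);\Z)
\]
is an isomorphism. The kernel of the second map is $H^1(\M(X),\mathcal{O})$, which gives the decomposition.

If $\M(X)$ is normal, then so is its coarse space $M$, and $\Pic^0(M)$ is projective \cite[Thm.~9.5.4]{Kle}. On the other hand, $H^1(M;\Z)=0$, so that $\Pic^0(M)$ is the vector space $H^1(M,\mathcal{O})=H^1(\M(X),\mathcal{O})$. This space must therefore vanish.
\end{proof}

For example, Starr \cite[Cor.~7.6]{Sta} proves that $\overline{\M}_{0,0}(X,e)$ is normal for a general hypersurface of degree $d$ whenever $2\le e\le n-d$.

\begin{remark}\label{sharp}
Theorem \ref{main} shows that its own range is optimal, for every $e$ and $m$. Restriction fails to be surjective in degree $N-2$ whenever $H^N(X;\Z)\ne H^N(\PP^n;\Z)$, and so for each smooth hypersurface of degree at least three to which the theorem applies. The hypothesis $N\ge3$ is needed as well. For a smooth quadric surface, $\M(X)$ has $e+1$ connected components, while the conclusion of the theorem would give two.
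\end{remark}

\begin{remark}\label{indexone}
For lines, the Lefschetz theorem also holds when $\iota=1$ \cite{DM,Dia}. For conics, it does not. Let $X\subset\PP^4$ be a general quartic threefold. Its lines form a smooth curve \cite[Thm.~V.4.3]{Kol}, so that each line $\ell$ has normal bundle $\mathcal{N}\cong\mathcal{O}\oplus\mathcal{O}(-1)$. The double covers of lines form a smooth closed substack of $\overline{\M}_{0,0}(X,2)$, of dimension three. At such a cover $f:C\to\ell$, the tangent space to $\overline{\M}_{0,0}(X,2)$ has dimension at most
\[
\dim\overline{\M}_{0,0}(\ell,2)+h^0(C,f^*\mathcal{N})=2+1 .
\]
This substack is therefore also open. Since $X$ contains smooth conics \cite{CMW}, the space $\overline{\M}_{0,0}(X,2)$ is disconnected, although $N=3$.
\end{remark}

\begin{remark}
Our argument is cohomological throughout. We do not prove that $\M(X)$ is simply connected when $N\ge4$, though Theorem \ref{main} shows that its first homology group then vanishes.
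\end{remark}

\end{document}
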